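# Swarup's strong accessibility conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Swarup's strong accessibility conjecture: in every hyperbolic group, the process of alternately splitting maximally over finite and two-ended subgroups terminates. This was known only for groups that are virtually without 2-torsion. The proof applies to every finitely presented group satisfying the ascending chain condition on the allowed edge groups. In particular, the JSJ hierarchy of every CAT(0) group over virtually abelian subgroups is finite. As applications, we complete the characterization of hyperbolic groups of conformal dimension one, reduce Gromov's surface subgroup question to the rigid case with no assumption on torsion, and prove a hierarchical form of Guirardel–Levitt vertex finiteness.

## 1. Introduction

Let $G$ be finitely presented. *Swarup's process* repeats the following round.

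1. Split over finite subgroups so that all vertex groups have at most one end [Du].
2. Split each one-ended vertex group *maximally* over two-ended subgroups. This means that no new vertex group has a nontrivial splitting over a two-ended subgroup in which its incident edge groups are elliptic.

These splittings are minimal, and the next round is applied to the resulting vertex groups. The process *terminates* if, after finitely many rounds, no remaining group splits over a finite or two-ended subgroup. Old edge groups need not be elliptic in later splittings, so ordinary accessibility does not apply.

**Swarup's conjecture** ([Be]; see [Va]). *If $G$ is hyperbolic, the process terminates.*

### Previous results

Guirardel and Levitt [GL1] showed that, up to isomorphism, only finitely many vertex groups occur in the splittings of a hyperbolic group over virtually cyclic subgroups. This controls one step of the process.

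Delzant and Potyagailo [DP] stated a hierarchical accessibility theorem, from which Vavrichek [Va] deduced the conjecture for groups without 2-torsion. Louder and Touikan [LT] found an error in [DP] and proved the best result known so far (see also [Hi]). They showed that slender JSJ hierarchies of finitely presented groups are finite, assuming an ascending chain condition and that *no slender subgroup has an infinite dihedral quotient*. Their results cover hyperbolic groups that are virtually without 2-torsion.

One cannot expect to remove torsion by passing to finite index. All hyperbolic groups are virtually torsion-free if and only if all are residually finite [KW], and counterexamples to residual finiteness have been announced [O, LM].

### Results

Call a family of subgroups *Noetherian* if it contains no infinite strictly ascending chain.

**Theorem A.** *Let $G$ be a finitely presented group whose family of virtually cyclic subgroups is Noetherian. Then Swarup's process terminates. In particular, it terminates for all hyperbolic groups and all CAT(0) groups.*

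**Theorem B.** *Let $G$ be finitely presented. Let $\mathcal A$ be its family of virtually cyclic subgroups or its family of virtually polycyclic subgroups, and suppose that $\mathcal A$ is Noetherian.*

1. *Repeatedly passing to vertex groups of JSJ decompositions over $\mathcal A$ leads in finitely many steps to groups that lie in $\mathcal A$ or have trivial JSJ decomposition.*
2. *$G$ has a finite hierarchy over $\mathcal A$ whose terminal groups lie in $\mathcal A$ or do not split over $\mathcal A$.*

The virtually cyclic subgroups of a group hyperbolic relative to virtually polycyclic subgroups form a Noetherian family [GL1, Lemma 2.5]. In a CAT(0) group, the virtually polycyclic subgroups are the virtually abelian ones, and they form a Noetherian family [BH, II.7.5 and II.7.8].

Both theorems follow from a statement about arbitrary hierarchies. A group is *slender* if all its subgroups are finitely generated. Call a nonempty family $\mathcal A$ of slender subgroups of $G$ *admissible* if it is closed under conjugation, subgroups, and overgroups of index two. An *$\mathcal A$-forest* is a simplicial forest with an action without inversions whose edge stabilizers lie in $\mathcal A$.

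An *$\mathcal A$-hierarchy* of $G$ is a sequence $T^0,T^1,\dots$ of $\mathcal A$-forests for $G$, with $T^0$ a tree, together with equivariant identifications of the vertices of $T^n$ with the components of $T^{n+1}$. The *nodes of level $n$* are the components of $T^n$. Thus a node $c$ has a stabilizer $G_c$ acting on a tree $T_c$, possibly a point, whose vertices are nodes of the next level. A *branch* is a sequence of nodes $(c_n)_{n\ge0}$, starting at level $0$, with $c_{n+1}$ a vertex of $T_{c_n}$. The hierarchy has *finite depth* if $T^n$ has no edges for all large $n$. The stabilizers of nodes of large level are then its *terminal groups*.

**Theorem C.** *Let $G$ act freely and cocompactly on a connected simplicial 2-complex with $H_1(\,\cdot\,;\mathbb F_2)=0$, as every finitely presented group does. Let $\mathcal A$ be admissible and Noetherian. For every $\mathcal A$-hierarchy $\mathcal H$ of $G$, there is an $\mathcal A$-hierarchy of finite depth each of whose terminal groups lies in $\mathcal A$ or fixes a branch of $\mathcal H$.*

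What is new is that dihedral actions are unrestricted. We do not remove the chain condition. The one used in [LT] is somewhat weaker than ours, and [LT] also treats relative presentations.

The first two corollaries below were proved for groups without 2-torsion by Carrasco and Mackay [CM] and by Wilton [Wi], respectively. Theorem A supplies the missing step in their arguments. The first completes the answer to a question of Bonk and Kleiner.

**Corollary D.** *Let $G$ be hyperbolic and not virtually free. Then $\partial G$ has Ahlfors regular conformal dimension $1$ if and only if $G$ has a finite hierarchy over virtually cyclic subgroups whose terminal groups are virtually cyclic or virtually Fuchsian.*

**Corollary E.** *Every one-ended hyperbolic group contains a quasiconvex surface subgroup, or a one-ended quasiconvex subgroup that does not split over any virtually cyclic subgroup.*

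**Corollary F.** *Let $G$ be hyperbolic relative to virtually polycyclic subgroups. Over all choices in Swarup's process, the number of rounds is bounded, and only finitely many isomorphism types of groups occur.*

### Method

The arguments of [DP, LT] map a 2-complex with slender stabilizers to $T\cup\partial T$, cut it along Dunwoody tracks [Du], and count triangles. A stabilizer acting dihedrally fixes no point of $T\cup\partial T$, so the map need not exist.

We send such a vertex to its whole axis, and we regard a triangle as a right-angled hexagon. Cutting a hexagon along orthogonal arcs produces rectangles and either one hexagon or two pentagons, so area is preserved. Sections 2 and 3 introduce a class of complexes on which this operation can be iterated. They are reminiscent of boundary patterns in Haken hierarchies.

In Section 4 we follow the strategy of [LT] and wait until the polygons and their adjacencies stabilize. To show that the stable complex is tree-like, we use a second monotone quantity, $3E-2V$ (Sections 5 and 6).

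In Sections 2–6 we fix $G$, $\mathcal A$ and $\mathcal H$ as in Theorem C. Homology has coefficients in $\mathbb F_2$. We use the standard fact that a slender group acting on a tree either fixes a vertex, or contains a hyperbolic element and preserves its axis.

## 2. Frames and models

A *frame* is an oriented graph in which directed paths have bounded length and every vertex has either two outgoing edges or none. A vertex with none is a *sink*. A frame may have multiple edges, and need not be connected or locally finite.

The *depth* of a vertex is the length of the longest directed path starting there. Thus the tail of an edge is deeper than its head. Paths and cycles ignore orientations unless called directed, and $|z|$ denotes the length of $z$. A frame is *reduced* if it has no embedded cycle of length at most $4$. A *$G$-frame* is a frame with an orientation-preserving action of $G$.

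One may picture a non-sink as a segment whose out-edges record what its two ends abut on. A cycle is then a right-angled polygon: its vertices are the sides and its edges are the corners.

If the sink stabilizers of a $G$-frame lie in $\mathcal A$, then so do all vertex stabilizers. This follows by induction on depth, because the stabilizer of a non-sink has a subgroup of index at most two fixing an out-edge.

**Lemma 2.1.** *For every $G$-frame $Y$ there are a reduced $G$-frame $Y^r$ and an equivariant surjection $q:Y\to Y^r$, sending vertices to vertices and edges to edges or vertices, such that:*

*(a) $q$ restricts to a bijection on sinks;*

*(b) $q$ is bijective on components and surjective on $H_1$;*

*(c) if the heads of the two out-edges of a vertex have the same image, then $q$ collapses both edges.*

The map $q$ need not preserve orientations.

*Proof.* We build $Y^r$ by induction on depth in $Y$, starting with the sinks. Let $R$ be the reduced frame obtained from the vertices of depth less than $d$. Let $s$ have depth $d$, with out-edges ending at $a$ and $b$. Define $q(s)$ according to the distance from $q(a)$ to $q(b)$ in $R$.

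- At distance $0$, put $q(s)=q(a)$.
- At distance $1$, let $q(s)$ be the head of the edge joining them.
- At distance $2$, let $q(s)$ be their unique common neighbour.
- Otherwise, let $q(s)$ be a new vertex, indexed by the set $\{q(a),q(b)\}$, with out-edges to $q(a)$ and $q(b)$.

An embedded cycle through exactly one new vertex has length at least $5$. A 4-cycle through two new vertices would force their indices to agree. So the enlarged frame is reduced. The construction is equivariant, and (a) and (c) hold.

For (b), write $y\approx y'$ if some path from $y$ to $y'$ maps to a null-homologous loop. We show by induction that vertices with the same image are equivalent. If the edge $sa$ is collapsed, then $s\approx a$. If it maps to the same edge as an edge $s'a'$, with $q(s')=q(s)$ and with $a'$ of depth less than $d$, then $a\approx a'$, and hence $s\approx s'$. It follows that a vertex of depth $d$ mapped into $R$ is equivalent to one of smaller depth, and that two vertices mapped to the same new vertex are equivalent. This completes the induction. Every edge path in $Y^r$ therefore lifts up to null-homologous detours, which proves (b). ∎

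**Definition.** A *model of level $n$* consists of:

- a reduced $G$-frame $Y$ with sink stabilizers in $\mathcal A$;
- a $G$-invariant set of embedded cycles of length $5$ or $6$, called *polygons*, which spans $H_1(Y)$ and has finitely many orbits;
- an equivariant map $\lambda$ from the components of $Y$ to the nodes of level $n$ of $\mathcal H$.

Its *area* is $\sum(|P|-4)$, summed over representatives of the orbits of polygons.

There is a connected model of level $0$. Take the 1-skeleton of the complex in Theorem C, subdivide each edge, and orient the two halves away from the midpoint. The triangles become hexagons.

In a reduced frame, a closed path of length at most $6$ is null-homotopic or is an embedded cycle of length $5$ or $6$. Indeed, if it repeats a vertex, it splits into two closed paths of length at most $4$. Lemma 2.1 therefore gives the following.

**Lemma 2.2.** *Let $Y$ be a $G$-frame with sink stabilizers in $\mathcal A$ and a map $\lambda$ as above. Suppose $H_1(Y)$ is spanned by the orbits of closed paths $z_1,\dots,z_k$ of length at most $6$. Then $Y^r$ is a model whose polygons are the translates of those $q(z_i)$ that are embedded cycles. Its area is at most $\sum\max(|z_i|-4,0)$.* ∎

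The *link* $\mathrm{Lk}(s)$ of a vertex of a model is the graph whose vertices are the edges at $s$, in which each polygon through $s$ joins its two edges at $s$. The model is *taut* if, for every out-edge $\varepsilon$ of every vertex $s$, all neighbours of $\varepsilon$ in $\mathrm{Lk}(s)$ lie in one component of $\mathrm{Lk}(s)-\varepsilon$.

**Lemma 2.3.** *If a model is not taut, there is a model of smaller area with the same $G$-set of components and the same map $\lambda$.*

*Proof.* Suppose the condition fails for $\varepsilon:s\to u$, and let $\varepsilon'$ be the other out-edge of $s$. Then some component $Z$ of $\mathrm{Lk}(s)-\{\varepsilon,\varepsilon'\}$ is adjacent to $\varepsilon$ and not to $\varepsilon'$. The vertices of $Z$ are edges of $Y$ with head $s$. Translates of $Z$ are equal or disjoint, and $gZ=Z$ implies $g\varepsilon=\varepsilon$.

For every $g\in G$, slide the heads of the edges in $gZ$ along $g\varepsilon$, from $gs$ to $gu$. No $g\varepsilon$ is itself moved, because $s$ and $u$ have different depths. The result is a $G$-frame with the same sinks, equivariantly homotopy equivalent to $Y$.

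If a polygon enters $gs$ along an edge of $gZ$, it leaves along another edge of $gZ$ or along $g\varepsilon$. After sliding and cancelling backtracks, the first kind of passage keeps its length and the second becomes shorter by one. The second kind occurs. Now apply Lemma 2.2. ∎

## 3. Cutting a model

**Proposition 3.1.** *For every model $Y$ of level $n$ there is a model $Y'$ of level $n+1$ with $\operatorname{area}(Y')\le\operatorname{area}(Y)$. Moreover, there is an $\mathcal A$-forest whose components correspond equivariantly to the components of $Y$, and whose vertices are the components of $Y'$.*

The proof occupies this section. The construction will be used again later.

**Step 1: axes.** For a vertex $s$ in a component with $\lambda$-value $c$, the stabilizer $G_s$ acts on $T_c$. Call $s$ *axial* if $G_s$ fixes no vertex of $T_c$. If $s$ is axial and $s\to u$ is an edge, then $G_u$ contains a subgroup of index at most two in $G_s$. So $u$ is axial, with the same axis.

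Collapse each component of the subgraph spanned by the axial vertices to a point. We obtain a $G$-frame $Y^\flat$ in which each such point is a sink, equipped with an invariant line in $T_c$. The images $P^\flat$ of the polygons span $H_1(Y^\flat)$. We discard those that are single points.

**Step 2: placing the vertices.** We assign to each vertex $s$ of $Y^\flat$ a subtree $L_s$ of the relevant tree $T_c$, equivariantly and by induction on depth.

For an axial sink, $L_s$ is its line. For any other sink, $L_s$ is a vertex fixed by $G_s$. Now let the out-edges of $s$ end at $a$ and $b$. If $L_a$ and $L_b$ are disjoint, let $L_s$ be the shortest segment joining them. Otherwise, let $L_s$ be a vertex of $L_a\cap L_b$ fixed by $G_s$. Such a vertex exists because $G_s$ is elliptic and preserves this subtree.

The construction has the following property:

$$\text{for each edge }\varepsilon=su,\text{ the intersection }L_s\cap L_u\text{ is a single vertex }p(\varepsilon).\tag{1}$$

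Let $P^\flat$ have successive vertices $s_1,\dots,s_k$ and edges $\varepsilon_i=s_is_{i+1}$, with indices modulo $k\le6$. Its *side* at $s_i$ is the geodesic $\gamma_i=[p(\varepsilon_{i-1}),p(\varepsilon_i)]\subset L_{s_i}$. The sides form a closed path in $T_c$. By (1), consecutive sides share no edge, so an edge of $T_c$ lies in at most three sides. It also lies in an even number of sides. Hence

$$\text{each edge of }T_c\text{ lies in no side, or in exactly two non-consecutive sides.}\tag{2}$$

**Step 3: tracks and pieces.** A *crossing* is a pair $(s,e)$ with $e$ an edge of $L_s$. Relate $(s_i,e)$ to $(s_j,e)$ whenever $e$ lies in the sides at $s_i$ and $s_j$ of some polygon. A *track* is a class of the equivalence relation so generated. Each track lies over a single edge $e$.

Define an oriented graph $\hat Y$. Its vertices are:

- the pairs $(s,w)$, with $w$ a vertex of $L_s$;
- the pairs $(t,w)$, with $t$ a track over an edge $e$ and $w$ an endpoint of $e$.

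Its edges are:

- an *old edge* $(s,p(\varepsilon))\to(u,p(\varepsilon))$ for each edge $\varepsilon:s\to u$ of $Y^\flat$;
- a *new edge* $(s,w)\to(t,w)$ for each crossing $(s,e)\in t$ and each endpoint $w$ of $e$.

If $s$ is not a sink, then $L_s$ is the segment joining the points $p(\varepsilon)$ of its two out-edges, so every $(s,w)$ has exactly two out-edges. The same is true when $L_s$ is a line. All other vertices of $\hat Y$ are sinks. They come from non-axial sinks of $Y$ or from tracks. Their stabilizers lie in $\mathcal A$, since the stabilizer of a track fixes an edge of $T_c$. The maximal length of a directed path increases by at most one. So $\hat Y$ is a $G$-frame. The second coordinate $w$ is constant on components and defines a map $\lambda$ to the nodes of level $n+1$.

Let $R$ be the finite subtree covered by the sides of $P^\flat$. For each vertex $w$ of $R$ we define a closed path $P_w$ in $\hat Y$, called a *piece* of $P$. Go around $P^\flat$ and keep the edges $\varepsilon_i$ with $p(\varepsilon_i)=w$. Whenever the sides leave $w$ through an edge $e$ along $\gamma_i$ and return along $\gamma_j$, insert the path $(s_i,w)\to(t,w)\leftarrow(s_j,w)$.

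Each edge of $R$ contributes four new edges to the pieces, and $R$ has one more vertex than it has edges. Thus

$$\sum_w\bigl(|P_w|-4\bigr)=|P^\flat|-4.\tag{3}$$

If there is more than one piece, then all pieces have length at least $4$. Indeed, each has at least two inserted paths, or else has one inserted path and, by (2), at least two old edges.

**Step 4: homology.** Replace each vertex $s$ of $Y^\flat$ by a copy of $L_s$, attaching each incident edge $\varepsilon$ at $p(\varepsilon)$. This does not change the homotopy type. Attach a disc along the lift of each $P^\flat$ that follows its sides. The resulting complex $X$ has $H_1(X)=0$.

In each disc, join the two boundary points over the midpoint of each edge of $R$ by an arc. Since $R$ is a tree, these arcs can be chosen disjoint. The tracks now appear as disjoint connected graphs in $X$. Collapsing each to a point gives a complex $\bar X$ with the same components as $X$ and with $H_1(\bar X)=0$.

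Let $\hat X$ be $\hat Y$ with a disc attached along each piece. Then $\bar X$ is obtained from $\hat X$ by identifying the two vertices belonging to each track. Up to homotopy, this is the same as joining them by an edge. Let $S$ be the graph with one vertex for each component of $\hat X$ and one edge for each track. There is an exact sequence

$$0\to H_1(\hat X)\to H_1(\bar X)\to H_1(S)\to0.$$

Hence the pieces span $H_1(\hat Y)$, and $S$ is a forest whose components correspond to those of $Y$. The stabilizer of a track lies in $\mathcal A$ and fixes both of its ends, so $S$ is an $\mathcal A$-forest.

Put $Y'=\hat Y^r$. By Lemma 2.2 and (3), this is a model of area at most that of $Y$. ∎

## 4. Stabilization

Start with a connected model of level $0$. At each level $n$, apply Lemma 2.3 until the model is taut, call the result $Y_n$, and then cut it. The area is a non-increasing non-negative integer, so it is eventually constant. From then on, $Y_{n+1}=Y_n'$.

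When the area is constant, no edge of a polygon is collapsed in Step 1. Also, the pieces of length greater than $4$ coming from a set of orbit representatives map isomorphically to polygons in distinct orbits. By (3), either a polygon has exactly one such piece, or it is a hexagon giving two pentagons. The second event increases the number of orbits of polygons, which is bounded by the area, so it eventually stops occurring.

Thus, for large $n$, each polygon $P$ of $Y_n$ has one *surviving piece* $P_w$ of length $|P|$, and all its other pieces have length $4$. We call these other pieces *rectangles*. The surviving piece maps isomorphically to a polygon $P'$ of $Y_{n+1}$, and every polygon of $Y_{n+1}$ arises in this way.

The nodes $\lambda(P),\lambda(P'),\lambda(P''),\dots$ determine a branch of $\mathcal H$, which we call the *colour* of $P$. Colours are equivariant, and $P'$ has the same colour as $P$.

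**Lemma 4.1.** *For large $n$ there is an equivariant family of isomorphisms of unoriented cycles $\theta_P:P\to P'$ such that, if $P$ and $Q$ have the same colour, then $\theta_P$ and $\theta_Q$ agree on each common edge, including its endpoints.*

*Proof.* It suffices to define a map to the surviving piece $P_w$. Let $\varepsilon=su$ be an edge of $P$ such that $w$ lies on the side at $s$ or the side at $u$. If $p(\varepsilon)=w$, send $\varepsilon$ to the corresponding old edge. Otherwise $w$ lies in only one of $L_s$ and $L_u$, say $L_s$. Send $\varepsilon$ to the new edge at $(s,w)$ in the direction of $p(\varepsilon)$, with $s\mapsto(s,w)$. This rule depends only on $\varepsilon$ and $w$.

Every edge of $P_w$ is obtained in this way. Since $|P_w|=|P|$, the rule applies to every edge of $P$ and is a bijection on edges.

The rule is also consistent at each vertex $u$ of $P$. If $w$ lies on the side at $u$, both incident edges send $u$ to $(u,w)$. If not, both neighbouring sides contain the first edge from $w$ towards the side at $u$. Both incident edges then send $u$ to the same vertex $(t,w)$. ∎

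A *coloured edge* of $Y_n$ is a pair $(\varepsilon,x)$ such that $\varepsilon$ lies on a polygon of colour $x$. Let $\mathcal E_n$ be the set of coloured edges. It has finitely many orbits, and its stabilizers lie in $\mathcal A$. Lemma 4.1 gives equivariant surjections $\mathcal E_n\to\mathcal E_{n+1}$.

The number of orbits in $\mathcal E_n$ is eventually constant. Following one representative of each orbit then gives finitely many ascending chains of stabilizers. Since $\mathcal A$ is Noetherian, we can fix $N$, large enough for all of the above, such that

$$\mathcal E_n\to\mathcal E_{n+1}\text{ is bijective for all }n\ge N.\tag{4}$$

This is the only use of the chain condition. By (4), the map $P\mapsto P'$ is injective for $n\ge N$.

## 5. A second monotone quantity

For a finite graph with $V$ vertices and $E$ edges, put

$$\chi=V-E,\qquad \varphi=2V-E,\qquad \mu=3E-2V=\varphi-4\chi.$$

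Let $\mathcal Q$ be a finite set of polygons of $Y_n$, where $n\ge N$. A *gluing* of $\mathcal Q$ is a graph obtained from the disjoint union of these polygons by identifying some closed edges that coincide in $Y_n$. We require that all such identifications between polygons of the same colour are made. Let $W_0(\mathcal Q)$ be the gluing in which only the required identifications are made.

**Proposition 5.1.** *Every gluing $W$ of $\mathcal Q$ satisfies $\mu(W)\ge\mu(W_0(\mathcal Q))$.*

*Proof.* Let $\mathcal Q'=\{P':P\in\mathcal Q\}$. By Lemma 4.1 and (4), $W_0(\mathcal Q')\cong W_0(\mathcal Q)$. After enough iterations of $\mathcal Q\mapsto\mathcal Q'$, polygons of different colours lie in different components, and then $W_0$ is the only gluing. So it suffices to construct a gluing $W'$ of $\mathcal Q'$ with $\mu(W')\le\mu(W)$.

If two edges at a vertex of $W$ have the same image in $Y_n$, identify them. This gives a gluing with one edge fewer and at most one vertex fewer, so it lowers $\mu$. We may therefore assume that $W\to Y_n$ is an immersion.

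*Cutting $W$.* No edge of $W$ is collapsed in $Y_n^\flat$. So the vertices and edges of $W$ inherit subtrees $L_s$ and points $p(\varepsilon)$ satisfying (1). For a vertex $s$ of $W$, let $I_s\subset L_s$ be the union of the sides at $s$ of the polygons through $s$. These polygons are chained together by common edges at $s$, so $I_s$ is a finite subtree.

Apply Step 3 of Section 3 to $W$ and the polygons in $\mathcal Q$, using $I_s$ in place of $L_s$. We obtain a finite graph $\hat W$, which is the union of the pieces. Each piece is embedded in $\hat W$. If there are $\nu$ crossings and $\tau$ tracks, we have added $\nu+2\tau$ vertices and $2\nu$ edges. Hence

$$\varphi(\hat W)=\varphi(W)+4\tau,\qquad\chi(\hat W)=\chi(W)-\nu+2\tau.\tag{5}$$

The natural map $\hat W\to\hat Y_n$ preserves orientations and is injective on the out-edges of each vertex. List the vertices of $\hat W$ in order of increasing depth of their images. Each vertex is then joined to earlier ones exactly by its out-edges, of which there are at most two.

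*Folding.* Contract the edges of $\hat W$ that are collapsed by the composite $\hat W\to\hat Y_n\to Y_{n+1}$. Then perform Stallings folds [St] until the map to $Y_{n+1}$ is an immersion. Let $\rho:\hat W\to U$ be the resulting quotient map. It is bijective on components and surjective on $H_1$. The graph $U$ has no embedded cycle of length at most $4$, so $\rho$ kills the homology class of every rectangle.

**Claim 1.** *Each component $C$ of $\hat W$ satisfies $\varphi(C)\ge4$.*

The graph $\hat W$ has no embedded cycle of length at most $3$. Such a cycle made of old edges would give one in $W$. Such a cycle through a vertex $(t,w)$ is also impossible, because the neighbours of $(t,w)$ are distinct and, by (1), pairwise non-adjacent.

The component $C$ contains a piece, so it has at least three vertices. Its first three vertices span at most two edges, and so span a graph with $\varphi\ge4$. Adding a further vertex with its out-edges does not decrease $\varphi$. This proves the claim.

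**Claim 2.** *Each component $C$ of $\hat W$ satisfies $\varphi(\rho C)\le\varphi(C)$.*

Build $C$ and its image one vertex at a time. A vertex $s$ with $j$ out-edges increases $\varphi$ by $2-j\ge0$. If $\rho(s)$ is already present, the value of $\varphi$ on the image does not increase.

If $\rho(s)$ is new, the out-edges of $s$ are not collapsed and their images are new. These images are distinct. Otherwise their heads would have the same image in $Y_{n+1}$, and both edges would be collapsed by Lemma 2.1(c). So the value of $\varphi$ on the image also increases by $2-j$. This proves the claim.

**Claim 3.** $\chi(U)\ge\chi(W)+\tau$.

Define a linear map $\delta$ from $C_1(\hat W)$ to the $\mathbb F_2$-vector space with basis the crossings. It sends old edges to $0$, and sends both new edges belonging to a crossing to that crossing.

Suppose $e$ lies in the sides of $P\in\mathcal Q$ at $s$ and $s'$. Take the sum of the pieces of $P$ that are separated from the surviving piece by $e$. This is a sum of rectangles, and $\delta$ sends it to $(s,e)+(s',e)$. By the definition of tracks, these vectors span a space of dimension $\nu-\tau$. So the kernel of $H_1(\hat W)\to H_1(U)$ has dimension at least $\nu-\tau$. Thus $\chi(U)\ge\chi(\hat W)+\nu-\tau$, and (5) proves the claim.

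*Conclusion.* Let $U_0\subset U$ be the union of the images of the surviving pieces. Let $U_1$ be the union of the components of $U$ that meet $U_0$. A connected graph has $\chi\le1$, so Claim 1 gives $\varphi(C)-4\chi(\rho C)\ge0$ for every component $C$ of $\hat W$. By Claims 2 and 3 and (5),

$$\mu(U_1)\le\sum_C\bigl(\varphi(C)-4\chi(\rho C)\bigr)=\varphi(W)+4\tau-4\chi(U)\le\mu(W).$$

Passing from $U_0$ to $U_1$ adds at least as many edges as vertices, so $\mu(U_0)\le\mu(U_1)$.

Finally, form $W'$ from the disjoint union of the surviving pieces by identifying edges with the same image in $U$. Identified edges coincide in $Y_{n+1}$. Suppose two polygons of $\mathcal Q'$ of the same colour share an edge. By (4), this edge comes from an edge shared by their predecessors in $W$. The rule in Lemma 4.1 shows that the surviving pieces already share the corresponding edge in $\hat W$. So $W'$ is a gluing of $\mathcal Q'$.

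The map $W'\to U_0$ is bijective on edges and surjective on vertices. Therefore $\mu(W')\le\mu(U_0)\le\mu(W)$. ∎

## 6. Proof of Theorem C

Put $Y=Y_N$. For a vertex $s$, consider the coloured edges $(\varepsilon,x)$ with $\varepsilon$ incident to $s$. Relate $(\varepsilon,x)$ to $(\eta,x)$ if a polygon of colour $x$ contains both $\varepsilon$ and $\eta$. A *fan* at $s$ is a class of the equivalence relation so generated.

Let $\Lambda_s$ be the following bipartite graph. Its vertices are the edges of $Y$ at $s$ and the fans at $s$. Each coloured edge $(\varepsilon,x)$ at $s$ is an edge of $\Lambda_s$, joining $\varepsilon$ to the fan of $(\varepsilon,x)$. Let $\Lambda_s^\downarrow$ be obtained from $\Lambda_s$ by deleting the vertices that are out-edges of $s$.

Each fan adjacent to $\varepsilon$ is also adjacent to a neighbour of $\varepsilon$ in $\mathrm{Lk}(s)$. A path in $\mathrm{Lk}(s)-\varepsilon$ gives a path in $\Lambda_s-\varepsilon$. Since $Y$ is taut, it follows that

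$$\text{for each out-edge }\varepsilon\text{ of }s,\text{ all neighbours of }\varepsilon\text{ lie in one component of }\Lambda_s-\varepsilon.\tag{6}$$

**Proposition 6.1.** *Every $\Lambda_s^\downarrow$ is a forest.*

*Proof.* Suppose $\Lambda_{s_0}^\downarrow$ contains an embedded cycle. For a set $J$ of coloured edges, let $\Lambda_s(J)$ be the subgraph of $\Lambda_s$ formed by the edges that belong to $J$. We first construct a finite set $J$, containing this cycle, such that (6) holds in every $\Lambda_s(J)$.

Start with the edges of the cycle, and treat the vertices $s$ of $Y$ in order of increasing depth. Let $D_1,\dots,D_k$ be the components of $\Lambda_s^\downarrow$ that are joined to an out-edge of $s$ by an element of $J$. Enlarge $J$ in two stages.

- For each $D_i$ and each out-edge adjacent to $D_i$ in $\Lambda_s$, make sure $J$ contains an edge joining them.
- Add finitely many edges of $D_i$ so as to connect, within $D_i$, the endpoints of all elements of $J$ that join $D_i$ to an out-edge.

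If an out-edge $\varepsilon$ is adjacent to several of the $D_i$, then by (6) each of these is also adjacent to the other out-edge. So (6) now holds in $\Lambda_s(J)$. It continues to hold, because later steps add no coloured edge lying on an out-edge of $s$. At each depth only finitely many vertices need treatment, and depth is bounded. So the final set $J$ is finite.

If $J$ contains $m$ coloured edges lying on $\varepsilon$, put $d(\varepsilon)=\max(m-1,0)$. Set

$$d=\sum_\varepsilon d(\varepsilon),\qquad \beta=\sum_s b_1(\Lambda_s(J)).$$

For each out-edge $\varepsilon$ of $s$, property (6) gives

$$b_1(\Lambda_s(J))=b_1(\Lambda_s(J)-\varepsilon)+d(\varepsilon).$$

A vertex has at most two out-edges, so $2b_1(\Lambda_s(J))$ is at least the sum of $d(\varepsilon)$ over the out-edges of $s$. At $s_0$ this inequality is strict, because of the cycle. Summing over $s$ gives $2\beta>d$.

Choose a finite set $\mathcal Q$ of polygons so large that each element of $J$ is an edge of $W_0=W_0(\mathcal Q)$, and that elements of $J$ in the same fan at $s$ have the same endpoint over $s$ in $W_0$. The fans in the graphs $\Lambda_s(J)$ then correspond to distinct vertices of $W_0$. Form a gluing $W$ by further identifying all elements of $J$ that lie on the same edge of $Y$.

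This removes $d$ edges. Over $s$ it removes $f_s-b_0(\Lambda_s(J))$ vertices, where $f_s$ is the number of fans in $\Lambda_s(J)$. Computing the Euler characteristic of $\Lambda_s(J)$ gives

$$f_s-b_0(\Lambda_s(J))=\sum_{\varepsilon\text{ at }s}d(\varepsilon)-b_1(\Lambda_s(J)).$$

So $2d-\beta$ vertices are removed in total. Therefore

$$\mu(W)-\mu(W_0)=-3d+2(2d-\beta)=d-2\beta<0,$$

which contradicts Proposition 5.1. ∎

We now build the hierarchy required by Theorem C. Its first $N$ forests are those given by Proposition 3.1. Its nodes of level $N$ are thus the components of $Y$.

Let $\Gamma$ be obtained from the disjoint union of all polygons of $Y$ by identifying common edges of polygons of the same colour. The edges of $\Gamma$ are the coloured edges, and its vertices are the fans. Attach to $Y$ the cone on each component of $\Gamma$, along the natural map $\Gamma\to Y$. The resulting 2-complex $Z$ has the same components as $Y$, and $H_1(Z)=0$. Each component of $\Gamma$ has a single colour, so the stabilizer of each cone point fixes a branch of $\mathcal H$.

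Let $Z^k$ be the subcomplex spanned by the cone points and the vertices of $Y$ of depth at least $k$. Then $Z^0=Z$, and for large $k$ the complex $Z^k$ is the discrete set of cone points. One obtains $Z^k$ from $Z^{k+1}$ by attaching, for each vertex $s$ of depth $k$, the cone on $\Lambda_s^\downarrow$ with apex $s$.

Define a bipartite $G$-graph $S_k$. Its vertices are the components of $Z^{k+1}$ and the vertices $s$ of depth $k$. It has one edge for each component of each $\Lambda_s^\downarrow$, joining $s$ to the component of $Z^{k+1}$ to which that component is attached.

By Proposition 6.1, $Z^k$ is homotopy equivalent to $Z^{k+1}$ with these vertices and edges added. So there is an exact sequence

$$0\to H_1(Z^{k+1})\to H_1(Z^k)\to H_1(S_k)\to0.$$

By induction, $H_1(Z^k)=0$ for all $k$, and $S_k$ is a forest whose components correspond to those of $Z^k$. Its edge stabilizers fix vertices of $Y$, so it is an $\mathcal A$-forest.

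Continue the hierarchy with $S_0,S_1,\dots$. Once a vertex of $Y$ has appeared as a node, give it trivial trees at all later levels. This hierarchy has finite depth. Each terminal group is the stabilizer of a vertex of $Y$, and so lies in $\mathcal A$, or is the stabilizer of a cone point, and so fixes a branch of $\mathcal H$. This proves Theorem C. ∎

## 7. Strong accessibility

An *$\mathcal A$-chain* is a sequence $G=G_0\ge G_1\ge\cdots$ in which $G_{n+1}$ is a vertex stabilizer of a minimal $\mathcal A$-tree $T_n$ for $G_n$. Say that the chain *stops* if it is eventually constant or eventually lies in $\mathcal A$.

**Proposition 7.1.** *Let $G$ and $\mathcal A$ be as in Theorem C. An $\mathcal A$-chain stops if, for infinitely many $n$, the group $G_{n+1}$ is elliptic in every $\mathcal A$-tree for $G_n$.*

*Proof.* Extend the chain equivariantly to a hierarchy $\mathcal H$, giving trivial trees to all other nodes. Then $G_n=G_{c_n}$ for a branch $(c_n)$. Let $\mathcal H'$ be the hierarchy of finite depth given by Theorem C.

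If some $G_n$ fixes a node of $\mathcal H'$, then by hypothesis some later $G_m$ fixes a vertex of the tree at that node. So some $G_n$ lies in a terminal group of $\mathcal H'$. If this terminal group lies in $\mathcal A$, we are done.

Otherwise $G_n$ fixes a branch $(c'_m)$ of $\mathcal H$. If this branch is $(c_m)$, then $G_n\le G_m$ for all $m$, and the chain is eventually constant. If not, let $m$ be the first level with $c_m\ne c'_m$. Then $G_{\max(m,n)}$ fixes two vertices of $T_{m-1}$, so it lies in $\mathcal A$. ∎

We recall the JSJ theory that we need, from [GL2]. An $\mathcal A$-tree is *universally elliptic* if its edge stabilizers are elliptic in every $\mathcal A$-tree. A *JSJ tree* is a minimal universally elliptic $\mathcal A$-tree whose vertex stabilizers are elliptic in every universally elliptic $\mathcal A$-tree. For the two families in Theorem B, the following hold.

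- A finitely presented group has a JSJ tree, and the vertex stabilizers of its minimal $\mathcal A$-trees are finitely presented.
- Let $Q$ be a vertex stabilizer of a JSJ tree that is not elliptic in every $\mathcal A$-tree. Then $Q$ is slender, or has a slender normal subgroup $F$ such that $Q/F$ is the fundamental group of a compact hyperbolic 2-orbifold ([FP]; [GL2, Theorem 4 and Section 6]).

**Proposition 7.2.** *Let $G$ and $\mathcal A$ be as in Theorem B. An $\mathcal A$-chain stops if, for infinitely many $n$, the group $G_{n+1}$ is elliptic in a JSJ tree of $G_n$.*

*Proof.* Suppose the chain does not stop. Then infinitely many $T_n$ are nontrivial. No $G_n$ is slender, because a nontrivial minimal tree for a slender group is a line, and the vertex stabilizers of such a line lie in $\mathcal A$.

By Proposition 7.1, some $G_n$ lies in a JSJ vertex group $Q$ as in the second statement above. Since $Q$ is not slender, it has a normal subgroup $F$ as described there.

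For $m\ge n$, the slender normal subgroup $F\cap G_m$ is elliptic in every $\mathcal A$-tree for $G_m$. Otherwise $G_m$ would preserve its axis and be slender. By minimality, $F\cap G_m$ acts trivially on $T_m$. Hence $F'=F\cap G_m$ is independent of $m\ge n$ and lies in $\mathcal A$.

Vertex stabilizers of nontrivial minimal trees have infinite index. So for large $m$, the group $G_m/F'$ is a finitely generated subgroup of infinite index in $Q/F$, and is therefore virtually free. Then $G_m$ acts on a tree all of whose stabilizers contain $F'$ with finite index. This is a universally elliptic $\mathcal A$-tree with vertex stabilizers in $\mathcal A$. Consequently the JSJ vertex groups of $G_m$ lie in $\mathcal A$ for all large $m$. The chain therefore stops, a contradiction. ∎

**Proof of Theorem B.** Minimal splittings of finitely generated groups have finitely many orbits of vertices. If the process in (1) did not end, König's lemma would give a chain contradicting Proposition 7.2.

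For (2), consider a group that is not in $\mathcal A$ and splits over $\mathcal A$. Use its JSJ tree if that tree is nontrivial, and any nontrivial minimal $\mathcal A$-tree otherwise. In both cases the vertex groups are elliptic in the JSJ tree, so the same argument applies. ∎

**Proof of Theorem A.** Let $\mathcal A$ be the family of virtually cyclic subgroups. Let $H$ be a one-ended group occurring in the process, let $T$ be its maximal splitting over two-ended subgroups, and let $S$ be a JSJ tree of $H$. We claim that the vertex stabilizers of $T$ are elliptic in $S$.

The edge stabilizers of $S$ are elliptic in $T$. By [GL2, Proposition 2.2], there is a minimal tree $R$ collapsing to $S$ such that each edge stabilizer of $T$ contains an edge stabilizer of $R$. Edge stabilizers of $R$ are elliptic in $S$, and they are infinite because $H$ is one-ended. So each edge stabilizer of $T$ has a finite-index subgroup that is elliptic in $S$, and is itself elliptic in $S$.

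Suppose a vertex stabilizer of $T$ is not elliptic in $S$. Its action on $S$ gives a nontrivial splitting over a virtually cyclic subgroup, in which its incident edge groups are elliptic. This splitting can be used to refine $T$, so its edge group is infinite by one-endedness. This contradicts the maximality of $T$ and proves the claim.

By Proposition 7.2, every chain occurring in Swarup's process stops. A virtually cyclic group is replaced by finite groups in the next round, so every such chain is eventually constant. König's lemma now shows that the process terminates. ∎

In a hyperbolic group, all groups occurring in Swarup's process are quasiconvex, since the edge groups at each step are quasiconvex.

**Proof of Corollary D.** We follow [CM]. Their Theorem 1.1 concerns a splitting over virtually cyclic subgroups of a hyperbolic group that is not virtually free. It says that the conformal dimension of the group is the maximum of $1$ and the conformal dimensions of the infinite vertex groups. Applied repeatedly, this gives the "if" direction.

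Conversely, take the finite hierarchy given by Theorem A. An infinite terminal group is one-ended and does not split over a two-ended subgroup. If it is not virtually Fuchsian, its conformal dimension is greater than $1$ by [Ma, Corollary 1.3]. Since it is quasiconvex, the same then holds for $G$. ∎

**Proof of Corollary E.** We follow [Wi]. In the finite hierarchy given by Theorem A, choose a one-ended group $H$ with no one-ended proper descendant. If $H$ does not split over a two-ended subgroup, we are done. Otherwise the vertex groups of its splitting are fundamental groups of finite graphs of finite groups, so they are virtually free. By [Wi, Theorem 6.1], a one-ended hyperbolic fundamental group of a graph of virtually free groups with virtually cyclic edge groups contains a quasiconvex surface subgroup. ∎

**Proof of Corollary F.** The group $G$ is finitely presented and satisfies the hypothesis of Theorem A. Every group in the process is again hyperbolic relative to virtually polycyclic subgroups [GL1, §2.4]. By vertex finiteness [GL1, Theorem 1.2], each isomorphism type gives rise to only finitely many isomorphism types in one round.

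If the number of rounds were unbounded, König's lemma would give an infinite sequence of isomorphism types, each obtained from the previous one by a nontrivial round. Transporting the splittings by isomorphisms would give a chain in Swarup's process that is not eventually constant. The proof of Theorem A excludes this. So the number of rounds is bounded, and only finitely many isomorphism types occur. ∎
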